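\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Stably irrational intersections of quadrics]{Stably irrational intersections of quadrics of large Fano index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a very general complex complete intersection of $r\geq 5$ quadrics is not stably rational if its dimension is at most $2r-1$. This improves the bound $r+1$ of Nicaise and Ottem, and shows that stably irrational intersections of quadrics exist in every Fano index.
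\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

The following notation is used in all sections.
\[\begin{array}{ll}
k & \mbox{an algebraic closure of $\mathbb{F}_2$}\\
r & \mbox{the number of quadrics}\\
n & \mbox{the dimension of their intersection in $\PP^{n+r}$}\\
s & \mbox{the integer $n-r+1$}\\
P & \mbox{the projective space $\PP^{2r-1}_k$, with coordinates $x_0,\dots,x_{2r-1}$}\\
\Omega^q_T & \mbox{the $q$-forms over $k$ on a $k$-scheme or $k$-algebra $T$}
\end{array}\]
\begin{enumerate}
\item A \emph{geometric DVR} is a discrete valuation ring $\OO$ essentially of finite type over $k$. As $k$ is perfect, $\Omega^1_{\OO}$ is a free $\OO$-module.
\item If $\eta$ is a $q$-form on a $k$-scheme and $c$ is a point with residue field $\kappa(c)$, then $\eta|_c\in\Omega^q_{\kappa(c)}$ is the pullback of $\eta$ to $\Spec\kappa(c)$.
\end{enumerate}

\section{Introduction}

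Let $X\subset\PP^{n+r}_{\mathbb{C}}$ be a smooth complete intersection of $r$ quadrics. We are interested in whether a very general such $X$ is stably rational, that is, whether $X\times\PP^m$ is rational for some $m$.

The canonical bundle of $X$ is $\OO_X(-s)$. If $s\leq 0$, then $X$ has a non-zero holomorphic $n$-form and is not stably rational. So the question concerns the case $s\geq 1$, where $X$ is Fano, and we call $s$ the index. At the other extreme, if $n\geq \binom{r+1}{2}-1$, then $X$ contains a linear space of dimension $r-1$ by \cite[Th\'eor\`eme 2.1]{DM}, and projection from it shows that a general $X$ is rational.

For $r\leq 3$ the answer is known. Fano intersections of one or two quadrics are rational. A very general intersection of three quadrics is not stably rational for $n=3$, by Hassett and Tschinkel \cite{HT}, and for $n=4$, by Hassett, Pirutka and Tschinkel \cite{HPT}. It is rational for $n\geq 5$. For larger $r$, the best result we know of is due to Nicaise and Ottem.

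\begin{thm}\cite[Section 7]{NO}\label{theorem NO}
Let $r\geq 3$ and $3\leq n\leq r+1$. Then a very general complete intersection of $r$ quadrics in $\PP^{n+r}_{\mathbb{C}}$ is not stably rational.
\end{thm}

This covers index $1$ and index $2$. It leaves open whether an intersection of quadrics of any higher index can be stably irrational. For hypersurfaces, arbitrarily large indices are reached by Totaro \cite{Totaro} and Schreieder \cite{Sch2}. There are extensions to complete intersections by Chatzistamatiou and Levine \cite{CL}, Nicaise and Ottem \cite{NO}, and Lange and Zhang \cite{LZ}, but these obtain a large index from an equation of large degree.

We show that every index occurs for quadrics, and that $s$ can be as large as $r$.

\begin{thm}\label{main theorem}
Let $r\geq 4$ and $1\leq n\leq 2r-1$, with $(r,n)\neq(4,7)$.
\begin{enumerate}
\item Over an uncountable algebraically closed field of characteristic $0$ or $2$, a very general complete intersection of $r$ quadrics in $\PP^{n+r}$ has no decomposition of the diagonal. In particular, it is neither stably rational nor retract rational.
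\item There is a smooth complete intersection of $r$ quadrics in $\PP^{n+r}$, defined over a number field, with the same properties over $\mathbb{C}$.
\end{enumerate}
\end{thm}

This range is wide enough to include families with smooth rational members. The next statement was proved for $n=4$ in \cite{HPT}.

\begin{cor}\label{deformation}
Let $n=6$ or $n\geq 8$, and let $r=\lfloor n/2\rfloor+1$. The family of smooth complete intersections of $r$ quadrics in $\PP^{n+r}_{\mathbb{C}}$ has both rational and stably irrational members. Thus, in each of these dimensions, stable rationality is not a deformation invariant of Fano manifolds of Picard rank one.
\end{cor}

The proof uses the specialization method of Voisin \cite{Voisin} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}. The obstruction is a differential form on an inseparable cover in characteristic $2$. Such forms were introduced by Koll\'ar \cite{Kollar} and applied to stable rationality by Totaro \cite{Totaro}. We make $s$ of the equations inseparable at once. This type of degeneration is due to Braune \cite{Braune}, who used it to show that very general complete intersections are not ruled when their total degree exceeds roughly two thirds of the dimension of the ambient space. Non-ruledness gives irrationality, but not stable irrationality.

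The arguments of \cite{Totaro,CL} require a universally $\CH_0$-trivial resolution of the special fibre, whose singular locus in our situation has expected dimension $s-1$. We do not construct a resolution. We prove instead that the form tends to zero along every arc that approaches the singular locus, and that this is enough. The idea of replacing the resolution by a vanishing statement comes from Schreieder's work on unramified cohomology \cite{Sch1,Sch2}. The main new step here is the vanishing itself, proved in Section \ref{estimate}.

\section{Preliminaries}

We collect what we need about zero-cycles and differential forms.

\subsection{Decomposition of the diagonal}

Let $X$ be a proper integral variety over an algebraically closed field $F$. Its generic point defines an $F(X)$-point $\delta_X$ of $X_{F(X)}$.

\begin{defn}
The variety $X$ has a \emph{decomposition of the diagonal} if there is a zero-cycle $z$ on $X$ with $\delta_X=z_{F(X)}$ in $\CH_0(X_{F(X)})$.
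\end{defn}

We use two standard facts, for which see \cite[Section 1]{CTP}. A smooth projective variety that is stably rational, or more generally retract rational, has a decomposition of the diagonal. Also, the existence of a decomposition of the diagonal is unaffected by an extension of algebraically closed fields.

The following lemma is the first step of the specialization method. It puts no condition on the singularities of the special fibre.

\begin{lem}[cf. \cite{Voisin,CTP}]\label{specialization}
Let $R$ be a complete DVR with residue field $k$ and fraction field $K$. Let $\mathcal{X}$ be a flat projective $R$-scheme whose generic fibre $X$ is geometrically integral and whose special fibre $Y$ is integral. If $X_{\overline{K}}$ has a decomposition of the diagonal, then so does $Y$.
\end{lem}
\begin{proof}
The integral closure of $R$ in a finite extension of $K$ is a complete DVR with residue field $k$, and base change to it does not change $Y$. So we may assume that $\delta_X=z_{K(X)}$ in $\CH_0(X_{K(X)})$ for a zero-cycle $z$ on $X$.

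Let $A$ be the local ring of $\mathcal{X}$ at the generic point of $Y$. It is a DVR with the same uniformizer as $R$, with fraction field $K(X)$ and residue field $k(Y)$. By \cite[Section 20.3]{Fulton}, the scheme $\mathcal{X}_A$ gives a specialization homomorphism
\[
\CH_0(X_{K(X)})\to\CH_0(Y_{k(Y)}).
\]
The tautological $A$-point of $\mathcal{X}_A$ shows that $\delta_X$ maps to $\delta_Y$. The class $z_{K(X)}$ maps to the base change of the specialization of $z$ to $Y$.
\end{proof}

\subsection{Traces of differential forms}

We need traces for all finite field extensions, including inseparable ones. They are provided by the following theorem of R\"ulling.

\begin{thm}\cite[Appendix A]{KSY}\label{transfers}
For each $q\geq 0$, the functor $T\mapsto H^0(T,\Omega^q_T)$ on smooth separated $k$-schemes extends to a presheaf with transfers, that is, to an additive contravariant functor on the category of finite correspondences.
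\end{thm}

By passing to the limit, the functor also applies to generic fibres of morphisms of smooth $k$-varieties. As $k$ is perfect, this includes finitely generated fields $L/k$ and regular curves over them. For a finite surjective morphism $f$ between such integral schemes, let $f_*$ be the action of the transpose of its graph. For a finite extension $E/L$ we write $\Tr_{E/L}:\Omega^q_E\to\Omega^q_L$ for this map. Composing correspondences gives the following properties.
\begin{enumerate}[(a)]
\item Traces are transitive in towers, and $\Tr_{E/L}(\alpha_E)=[E:L]\alpha$ for $\alpha\in\Omega^q_L$.
\item Let $C$ be a regular integral curve over $L$, and let $f:C\to\PP^1_L$ be a finite morphism. Then, for $\eta\in H^0(C,\Omega^q_C)$ and $t\in\PP^1(L)$,
\[
(f_*\eta)|_t=\sum_{f(c)=t}e_c\Tr_{\kappa(c)/L}(\eta|_c),
\]
where $e_c$ is the multiplicity of $c$ in the divisor $f^*(t)$.
\end{enumerate}

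\begin{cor}\label{reciprocity}
Let $L/k$ be a finitely generated field, and let $C$ be a regular proper integral curve over $L$. For $\eta\in H^0(C,\Omega^q_C)$ and $f\in L(C)^\times$, we have
\[
\sum_{c}v_c(f)\Tr_{\kappa(c)/L}(\eta|_c)=0,
\]
where $c$ runs over the closed points of $C$.
\end{cor}
\begin{proof}
If $f$ is algebraic over $L$, all the terms are zero. Otherwise $f$ defines a finite morphism $C\to\PP^1_L$, and by (b) the sum equals $(f_*\eta)|_0-(f_*\eta)|_\infty$. Since
\[
\Omega^q_{\PP^1_L}\cong(\Omega^q_L\otimes_L\OO_{\PP^1_L})\oplus(\Omega^{q-1}_L\otimes_L\OO_{\PP^1_L}(-2)),
\]
the form $f_*\eta$ is pulled back from $L$. So its values at $0$ and $\infty$ agree.
\end{proof}

\subsection{Forms vanishing along the boundary}

Let $\OO$ be a geometric DVR with uniformizer $\pi$. For $q\geq 1$, put
\[
N^q(\OO)=\pi\,\Omega^q_{\OO}+d\pi\wedge\Omega^{q-1}_{\OO}\subset\Omega^q_{\OO}.
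\]
These are the regular forms whose pullback to the residue field is zero. We regard $\Omega^q_{\OO}$ as a submodule of the module of $q$-forms on the fraction field.

\begin{defn}\label{vanishing}
Let $Y$ be a proper integral $k$-variety, let $U\subset Y$ be a smooth dense open subset, and let $\omega\in H^0(U,\Omega^q_U)$ with $q\geq 1$. We say that $\omega$ \emph{vanishes along the boundary} if
\[
\varphi^*\omega\in N^q(\OO)
\]
for every geometric DVR $\OO$ and every $k$-morphism $\varphi:\Spec\OO\to Y$ that sends the generic point into $U$ and the closed point into $Y\setminus U$.
\end{defn}

The morphism $\varphi$ is not required to be dominant.

\section{Computation on the special fibre}

In this section, $r\geq 3$ and $1\leq s\leq r$, so that $n=r+s-1\leq 2r-1$. Let $Q_1,\dots,Q_r\in k[x_0,\dots,x_{2r-1}]$ be quadratic forms. We give $\PP^{n+r}_k$ the coordinates $x_0,\dots,x_{2r-1},y_1,\dots,y_s$, and define $Y\subset\PP^{n+r}_k$ by
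\begin{equation}\label{equations}
y_i^2=Q_i(x)\quad(1\leq i\leq s),\qquad Q_i(x)=0\quad(s<i\leq r).
\end{equation}
The properties of $Y$ that we need are the following.

\begin{prop}\label{summary}
Suppose $Q_1,\dots,Q_r$ are general.
\begin{enumerate}
\item The scheme $Y$ is an integral complete intersection of dimension $n$.
\item There are a smooth dense open subset $U\subset Y$ and a nowhere vanishing form $\omega\in H^0(U,\Omega^{r-1}_U)$.
\item If $s\leq\binom{r-1}{2}$, then $\omega$ vanishes along the boundary.
\end{enumerate}
\end{prop}

We first bound the loci where the $Q_i$ degenerate. Parts (1) and (2) are then proved in Section \ref{form}, and part (3) in Section \ref{estimate}.

\subsection{The critical locus and the Hessian}

Let $B\subset P$ be the common zero locus of $Q_{s+1},\dots,Q_r$. No point of $Y$ has $x=0$. So forgetting the $y_i$ defines a finite morphism $\rho:Y\to P$, with image $B$.

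On an affine chart of $P$, say $x_0\neq 0$, put $g_i=Q_i/x_0^2$. A change of chart multiplies all the $g_i$ by the square of the same unit. In characteristic $2$, derivations are linear over squares. Hence the forms $dg_i$ define a homomorphism
\[
dQ:\OO_P(-2)^{\oplus r}\to\Omega^1_P.
\]
Let $P^\circ\subset P$ be the open set where $dQ$ has rank $r$, and let $\Sigma=B\setminus P^\circ$.

Suppose $dQ$ has rank $r-1$ at a closed point $p$. Then the subspace
\[
T_p=\bigcap_{i=1}^r\ker dg_i(p)
\]
of the tangent space of $P$ has dimension $r$. Up to a scalar, there is a unique non-zero $\lambda\in k^r$ such that $G=\sum\lambda_ig_i$ satisfies $dG(p)=0$. For vector fields $D_1,D_2$ near $p$, the value $(D_1D_2G)(p)$ depends only on $D_1(p)$ and $D_2(p)$. It is the polar form of the quadratic part of $G$ at $p$, and is therefore alternating. We call its restriction to $T_p$ the \emph{Hessian} at $p$. Its rank is even and does not depend on the chart.

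\begin{lem}\label{genericity}
For general $Q_1,\dots,Q_r$, the following hold.
\begin{enumerate}
\item $\dim B=n$ and $\dim\Sigma\leq s-1$.
\item At every closed point of $\Sigma$, the rank of $dQ$ is $r-1$ and the Hessian is non-zero.
\item The locus $\Sigma_2\subset\Sigma$ where the Hessian has rank $2$ has dimension at most $s-1-\binom{r-2}{2}$. It is empty if this number is negative.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ be the vector space of all tuples $(Q_1,\dots,Q_r)$, and fix $p\in P(k)$. In affine coordinates centred at $p$, the $g_i$ are arbitrary polynomials of degree at most $2$. So their constant, linear and quadratic parts vary independently over $V$.

The condition $p\in B$ is a condition of codimension $r-s$ on the constant parts. Suppose we add a condition of codimension $c$ on the linear and quadratic parts. As $p$ varies, the resulting incidence locus in $V\times P$ has dimension
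\[
\dim V+(2r-1)-(r-s)-c=\dim V+n-c.
\]
Its general fibre over $V$ then has dimension at most $n-c$, and is empty if $c>n$. Taking $c=0$ gives $\dim B=n$.

The linear parts form an $r\times(2r-1)$ matrix. It has rank at most $r-1$ in codimension $r$, so $\dim\Sigma\leq n-r=s-1$. It has rank at most $r-2$ in codimension $2(r+1)>n$, so this does not happen on $B$.

Now fix linear parts of rank $r-1$. This fixes $T_p$, and we fix a choice of $\lambda$. Every alternating form is the polar form of a quadratic form. So the Hessian is a surjective linear map from the space of quadratic parts to the space of alternating forms on $T_p$. In the latter space, the zero form has codimension $\binom r2\geq r>s-1$, which proves (2). The forms of rank at most $2$ have codimension $\binom{r-2}{2}$, which proves (3).
\end{proof}

From now on, we fix $Q_1,\dots,Q_r$ as in Lemma \ref{genericity}.

\subsection{The differential form}\label{form}

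This is Koll\'ar's construction \cite{Kollar}, carried out for several covers at once as in \cite{Braune}.

\begin{proof}[Proof of Proposition \ref{summary}(1) and (2)]
Since $Y$ is finite over $B$, it has dimension $n$ and is a complete intersection. Let $U=\rho^{-1}(P^\circ)$. On the chart $x_0=1$, the differentials of the equations \eqref{equations} are $dg_1,\dots,dg_r$. So $U$ is smooth. Its complement $\rho^{-1}(\Sigma)$ has codimension at least $r\geq 3$. By Serre's criterion, $Y$ is normal. It is also connected, being a complete intersection of positive dimension. Hence it is integral.

Let $\mathcal{E}$ be the cokernel of $dQ$ on $P^\circ$. It is locally free of rank $r-1$, and
\[
\det\mathcal{E}\cong\big(\Omega^{2r-1}_P\otimes\OO_P(2r)\big)|_{P^\circ}.
\]
The line bundle $\Omega^{2r-1}_P\otimes\OO_P(2r)$ is trivial on $P$. We fix a trivialization on all of $P$, which gives a generator of $\det\mathcal{E}$.

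On $Y$, each $g_i$ is a square or zero, so $dg_i=0$. Thus $\rho^*\Omega^1_P\to\Omega^1_U$ factors through $\rho^*\mathcal{E}$. On the chart $x_0=1$, we have
\[
\Omega^1_U=\rho^*\mathcal{E}\oplus\bigoplus_{i=1}^s\OO_U\,dy_i,
\]
and similarly on the other charts. So $\rho^*\det\mathcal{E}$ is a line subbundle of $\Omega^{r-1}_U$. We define $\omega$ to be the image of the chosen generator.
\end{proof}

\subsection{The estimate along arcs}\label{estimate}

Assume now that $s\leq\binom{r-1}{2}$. Since $\binom{r-1}{2}-\binom{r-2}{2}=r-2$, Lemma \ref{genericity}(3) gives
\begin{equation}\label{small locus}
\dim\Sigma_2\leq r-3.
\end{equation}

Let $\varphi:\Spec\OO\to Y$ be as in Definition \ref{vanishing}. Let $z\in\Sigma$ be the image of the closed point under $\rho\circ\varphi$, and let $Z$ be the closure of $z$. Let $A=\OO_{P,z}$, with maximal ideal $\mathfrak{p}$ and residue field $\kappa$. Then $\rho\circ\varphi$ is given by a local homomorphism $A\to\OO$.

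\subsubsection{Local coordinates}

Choose an affine chart containing $z$. From here on we only use that all the $dg_i$ vanish on $Y$, so we are free to renumber the $g_i$. By Lemma \ref{genericity}(2), we may assume that $dg_1,\dots,dg_{r-1}$ are independent at $z$. Choose $r$ of the affine coordinates, say $u_1,\dots,u_r$, such that
\[
dg_1,\dots,dg_{r-1},du_1,\dots,du_r
\]
is a basis of $\Omega^1_P$ near $z$. Let $\partial_1,\dots,\partial_r$ be the last $r$ vectors of the dual basis, and put $f_j=\partial_jg_r$. For every $h\in A$, we have
\begin{equation}\label{relative d}
dh\equiv\sum_{j=1}^r(\partial_jh)\,du_j\pmod{dg_1,\dots,dg_{r-1}}.
\end{equation}
Taking $h=g_r$ shows that, near $z$, the complement of $P^\circ$ is the common zero set of $f_1,\dots,f_r$. In particular, $f_j\in\mathfrak{p}$ for all $j$.

Let $p$ be a closed point of $Z$ in this neighbourhood. The vectors $\partial_j(p)$ form a basis of $T_p$. The function $G$ defining the Hessian can be taken to be $g_r$ plus a $k$-linear combination of $g_1,\dots,g_{r-1}$, and then $\partial_jG=f_j$. So the Hessian at $p$ has matrix $\big((\partial_if_j)(p)\big)_{i,j}$.

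Consider the $\kappa$-linear map
\[
\mathfrak{p}/\mathfrak{p}^2\to\kappa^r,\qquad h\mapsto(\partial_1h,\dots,\partial_rh).
\]
Let $W$ be its image, and let $W_0\subset W$ be the span of the images of $f_1,\dots,f_r$.

\begin{lem}\label{two directions}
We have $\dim W_0\geq 2$ and $\dim W\geq 3$.
\end{lem}
\begin{proof}
The dimension of $W_0$ is the rank of the Hessian at a general point of $Z$. It is even, and it is non-zero by Lemma \ref{genericity}(2). If it is at least $4$, there is nothing more to prove.

Otherwise, a general point of $Z$ lies in $\Sigma_2$, so $\dim Z\leq r-3$ by \eqref{small locus}. Then $\mathfrak{p}/\mathfrak{p}^2$ has dimension $2r-1-\dim Z\geq r+2$. As $k$ is perfect, the map $d:\mathfrak{p}/\mathfrak{p}^2\to\Omega^1_A\otimes\kappa$ is injective. The space $W$ is the image of $\mathfrak{p}/\mathfrak{p}^2$ in the quotient of $\Omega^1_A\otimes\kappa$ by $dg_1,\dots,dg_{r-1}$. Hence $\dim W\geq(r+2)-(r-1)=3$.
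\end{proof}

\subsubsection{Vanishing along the boundary}

We will write the numerator of $\omega$ as a wedge product with two factors that are differentials of elements of $\mathfrak{p}$. One factor compensates for the denominator, and the other forces the vanishing.

\begin{proof}[Proof of Proposition \ref{summary}(3)]
We use the same symbols for elements of $A$ and their images in $\OO$. Let $v$ be the valuation of $\OO$, let $\pi$ be a uniformizer, and let $\kappa'\supset\kappa$ be the residue field.

The generic point of $\Spec\OO$ maps into $U$, so the $f_j$ are not all zero in $\OO$. After renumbering the $u_j$, we may assume that $v(f_1)\leq v(f_j)$ for all $j$. By \eqref{relative d}, the following identity holds on $P$ near $z$:
\[
dg_1\wedge\dots\wedge dg_r\wedge du_2\wedge\dots\wedge du_r
=f_1\,dg_1\wedge\dots\wedge dg_{r-1}\wedge du_1\wedge\dots\wedge du_r.
\]
The right-hand side is $f_1$ times a generator of $\Omega^{2r-1}_A$. The trivialization used to define $\omega$ is regular and non-vanishing at $z$. Therefore
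\begin{equation}\label{local omega}
\varphi^*\omega=\varepsilon\,\frac{du_2\wedge\dots\wedge du_r}{f_1}\qquad\text{for some }\varepsilon\in\OO^\times.
\end{equation}

Let $e_1,\dots,e_r$ be the standard basis of $\OO^r$, and put
\[
M=\OO^r\Big/\OO\cdot\sum_{j=1}^r\frac{f_j}{f_1}\,e_j.
\]
This is a free $\OO$-module with basis $e_2,\dots,e_r$. For $h\in A$, let $Dh\in M$ be the class of $\sum_j(\partial_jh)e_j$.

All the $dg_i$ are zero in $\Omega^1_{\OO}$, because $\Spec\OO$ maps to $Y$. So \eqref{relative d} with $h=g_r$ gives $\sum_jf_j\,du_j=0$ in $\Omega^1_{\OO}$. As $\Omega^1_{\OO}$ is torsion-free, we may divide this relation by $f_1$. We obtain a well-defined linear map
\[
\mu:M\to\Omega^1_{\OO},\qquad e_j\mapsto du_j,
\]
and \eqref{relative d} shows that $\mu(Dh)=dh$ for every $h\in A$.

The vector space $M/\pi M$ is the quotient of $(\kappa')^r$ by a line. By Lemma \ref{two directions}, the images of $W_0\otimes_\kappa\kappa'$ and $W\otimes_\kappa\kappa'$ in it have dimensions at least $1$ and $2$, respectively. So there are an index $a$ and an element $h\in\mathfrak{p}$ such that $Df_a$ and $Dh$ are linearly independent modulo $\pi$. Extend them to a basis of $M$. The wedge product of this basis is a unit times $e_2\wedge\dots\wedge e_r$. Applying $\mu$ and using \eqref{local omega}, we get
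\[
\varphi^*\omega=\frac{df_a}{f_1}\wedge dh\wedge\theta\qquad\text{for some }\theta\in\Omega^{r-3}_{\OO}.
\]

If $b\in\pi^m\OO$ with $m\geq 1$, the Leibniz rule gives $db\in\pi^m\Omega^1_{\OO}+\pi^{m-1}\OO\,d\pi$. We have $v(f_a)\geq v(f_1)\geq 1$ and $v(h)\geq 1$. Hence
\[
\frac{df_a}{f_1}\in\Omega^1_{\OO}+\OO\,\frac{d\pi}{\pi},\qquad dh\in\pi\,\Omega^1_{\OO}+\OO\,d\pi.
\]
Since $d\pi\wedge d\pi=0$, the wedge product of these two forms lies in $\pi\,\Omega^2_{\OO}+d\pi\wedge\Omega^1_{\OO}$. It follows that $\varphi^*\omega\in N^{r-1}(\OO)$.
\end{proof}

\section{Stable irrationality criterion}

We now turn the form $\omega$ into an obstruction and deduce Theorem \ref{main theorem}.

\subsection{The general situation}

For smooth projective varieties, with $U=Y$, the next proposition is due to Totaro \cite[Lemma 2.2]{Totaro}.

\begin{prop}\label{criterion}
Let $Y$ be a proper integral $k$-variety and let $U\subset Y$ be a smooth dense open subset. Suppose that, for some $q\geq 1$, there is a non-zero form $\omega\in H^0(U,\Omega^q_U)$ that vanishes along the boundary. Then $Y$ has no decomposition of the diagonal.
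\end{prop}
\begin{proof}
Let $L=k(Y)$. We also write $\omega$ for its pullback to $U_L$. Define a homomorphism $\ev$ from the group of zero-cycles on $Y_L$ to $\Omega^q_L$ by setting, for a closed point $x$,
\[
\ev(x)=\begin{cases}\Tr_{\kappa(x)/L}(\omega|_x)&\text{if }x\in U_L,\\ 0&\text{otherwise.}\end{cases}
\]

We claim that $\ev$ factors through $\CH_0(Y_L)$. Let $\varphi:C\to Y_L$ be the normalization of an integral closed curve, and let $f\in L(C)^\times$. We have to show that $\ev(\varphi_*\operatorname{div}f)=0$. This is clear if $\varphi(C)$ does not meet $U_L$, so assume that it does. Then $\eta=\varphi^*\omega$ is a rational section of $\Omega^q_C$. Let $c\in C$ be a closed point, with image $x$. There are two cases.
\begin{enumerate}
\item Suppose $x\in U_L$. Then $\eta$ is regular at $c$, and property (a) of the trace gives
\[
\Tr_{\kappa(c)/L}(\eta|_c)=[\kappa(c):\kappa(x)]\Tr_{\kappa(x)/L}(\omega|_x)=\ev(\varphi_*c).
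\]
\item Suppose $x\notin U_L$. The local ring $\OO_{C,c}$ is a geometric DVR. Since $\omega$ vanishes along the boundary, $\eta$ is regular at $c$ and $\eta|_c=0$. So $\Tr_{\kappa(c)/L}(\eta|_c)=0=\ev(\varphi_*c)$.
\end{enumerate}
Thus $\eta\in H^0(C,\Omega^q_C)$, and Corollary \ref{reciprocity} gives
\[
\ev(\varphi_*\operatorname{div}f)=\sum_cv_c(f)\Tr_{\kappa(c)/L}(\eta|_c)=0.
\]
This proves the claim.

Now $\ev(\delta_Y)$ is the restriction of $\omega$ to the generic point of $Y$, which is non-zero. On the other hand, $\ev(z_L)=0$ for every zero-cycle $z$ on $Y$, since all closed points of $Y$ are $k$-rational and $\Omega^q_k=0$. Hence $\delta_Y\neq z_L$ in $\CH_0(Y_L)$.
\end{proof}

\subsection{Intersections of quadrics}

The criterion applies to every smooth lift of the variety constructed in the previous section.

\begin{prop}\label{lifts}
Let $r\geq 3$ and $1\leq s\leq\min\{r,\binom{r-1}{2}\}$, and let $Y$ be as in Proposition \ref{summary}. Let $R$ be a complete DVR with residue field $k$ and fraction field $K$. Let $F_1,\dots,F_r$ be quadratic forms over $R$ lifting the equations \eqref{equations}, and suppose they define a smooth complete intersection $X\subset\PP^{n+r}_K$. Then $X_{\overline{K}}$ has no decomposition of the diagonal.
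\end{prop}
\begin{proof}
Let $\mathcal{X}\subset\PP^{n+r}_R$ be defined by the $F_i$. Their reductions form a regular sequence, so $\mathcal{X}$ is flat over $R$. Its special fibre $Y$ is integral, and has no decomposition of the diagonal by Propositions \ref{summary} and \ref{criterion}. We conclude by Lemma \ref{specialization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
If $s\leq 0$, every smooth complete intersection of the given type has a non-zero global $n$-form, and the result follows from \cite[Lemma 2.2]{Totaro}. So assume $s\geq 1$. The condition $n\leq 2r-1$ says that $s\leq r$. If $r\geq 5$, then $r\leq\binom{r-1}{2}$. If $r=4$, then $n\leq 6$, so $s\leq 3=\binom{3}{2}$. In both cases Proposition \ref{lifts} applies.

For (1), take $R=W(k)$ in characteristic $0$ and $R=k[\![t]\!]$ in characteristic $2$. Every residue class in $R$ is uncountable, whereas only countably many elements of $R$ are algebraic over a given finitely generated subfield of $K$. Choosing the coefficients one at a time, we find lifts $F_1,\dots,F_r$ whose coefficients are algebraically independent over the prime field. They define the generic complete intersection of $r$ quadrics, which is smooth. By Proposition \ref{lifts}, it has no decomposition of the diagonal over $\overline{K}$. This property does not depend on the algebraically closed field containing the coefficients. So it holds for every complete intersection of this type and characteristic whose coefficients are algebraically independent over the prime field. These form the complement of countably many hypersurfaces in the parameter space.

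For (2), take $R=W(k)$ and let $F_i^0$ be the lifts with Teichm\"uller coefficients. These coefficients are zero or roots of unity. The tuples $(F_i^0+2G_i)_i$, where the $G_i$ are quadratic forms over $\mathbb{Z}$, are Zariski dense in the space of all tuples over $K$. So one of them defines a smooth complete intersection. It is defined over a number field, and by Proposition \ref{lifts} it has no decomposition of the diagonal over $\overline{K}$. The same then holds over $\overline{\mathbb{Q}}$ and over $\mathbb{C}$.
\end{proof}

\begin{rem}
Theorem \ref{main theorem} does not complete the classification. It says nothing about four quadrics in dimensions $7$ and $8$, or about $r\geq 5$ quadrics in the range $2r\leq n\leq\binom{r+1}{2}-2$. Our construction stops at $n=2r-1$ because all $r$ equations are then inseparable. For $n\geq 2r$ we would need more than $2r$ of the variables $x_j$, and $\det\mathcal{E}$ would be the restriction of a negative line bundle.
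\end{rem}

\section{Examples}

We end with some consequences of Theorem \ref{main theorem}, and with examples showing the role of the bound on $s$.

\subsection{Examples of stably irrational intersections of quadrics}

\begin{exmp}
The smallest case of Theorem \ref{main theorem} beyond Theorem \ref{theorem NO} is the intersection of four quadrics in $\PP^{10}$, a Fano sixfold of index $3$. For five quadrics, the cases beyond Theorem \ref{theorem NO} lie in $\PP^{12}$, $\PP^{13}$ and $\PP^{14}$, and have index $3$, $4$ and $5$. For each $s\geq 5$, a very general intersection of $s$ quadrics in $\PP^{3s-1}$ is stably irrational, of dimension $2s-1$ and index $s$. Together with Theorem \ref{theorem NO}, this gives examples of every positive index.
\end{exmp}

The rational members needed for Corollary \ref{deformation} come from a classical construction.

\begin{prop}\label{rational members}
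If $n\geq 2r-2$ and $n\geq 1$, there is a smooth rational complete intersection of $r$ quadrics in $\PP^{n+r}_{\mathbb{C}}$.
\end{prop}
\begin{proof}
Use coordinates $a_1,\dots,a_r,b_0,\dots,b_n$, and let $\Lambda\cong\PP^{r-1}$ be the linear space $b=0$. Let $X$ be defined by $r$ general quadrics containing $\Lambda$:
\[
\sum_{j=1}^r\sum_{l=0}^n c_{ijl}\,a_jb_l+q_i(b)=0\qquad(1\leq i\leq r).
\]
By Bertini's theorem, $X$ is smooth of dimension $n$ away from $\Lambda$. At a point of $\Lambda$, the Jacobian matrix reduces to the $r\times(n+1)$ matrix $\big(\sum_jc_{ijl}a_j\big)_{i,l}$. For a fixed point, this has rank less than $r$ for a set of coefficients of codimension $n-r+2>\dim\Lambda$. So a general $X$ is also smooth of dimension $n$ along $\Lambda$, and is therefore irreducible.

For general $b$, the equations form an invertible linear system in $a_1,\dots,a_r$. Hence the projection $X\dashrightarrow\PP^n$ from $\Lambda$ is birational.
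\end{proof}

\begin{proof}[Proof of Corollary \ref{deformation}]
We have $r\geq 4$, $n\in\{2r-2,2r-1\}$ and $(r,n)\neq(4,7)$. So Theorem \ref{main theorem} and Proposition \ref{rational members} both apply. The smooth complete intersections form a family over a connected base. They are Fano since $s\geq 1$, and they have Picard rank one by the Lefschetz hyperplane theorem.
\end{proof}

\subsection{Non-examples}

A non-zero form on the smooth locus of the special fibre is not by itself an obstruction to stable rationality.

\begin{exmp}
Let $r=s=3$, so that $n=5$. Parts (1) and (2) of Proposition \ref{summary} give a normal intersection of three quadrics $Y\subset\PP^8_k$ with a non-zero $2$-form $\omega$ on its smooth locus. A general intersection of three quadrics in $\PP^8$ is rational over an algebraically closed field of characteristic $0$. So $Y$ has a decomposition of the diagonal by Lemma \ref{specialization}. By Proposition \ref{criterion}, $\omega$ does not vanish along the boundary. Thus the hypothesis of Proposition \ref{summary}(3) cannot be dropped.
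\end{exmp}

\begin{exmp}
Consider the hypersurface $y^2=u_1u_2$ in the affine space with coordinates $y,u_1,u_2,u_3$. Formula \eqref{local omega} becomes
\[
\omega=\frac{du_2\wedge du_3}{u_2}.
\]
At the generic point of the singular line $y=u_1=u_2=0$, the spaces $W_0$ and $W$ coincide and have dimension $2$. On the blow-up of this line, $u_2$ is a uniformizer at the generic point of the exceptional divisor, and $\omega$ has a pole there. So the inequality $\dim W\geq 3$ in Lemma \ref{two directions} is needed. For $(r,n)=(4,7)$, Lemma \ref{genericity} only gives $\dim\Sigma_2\leq r-2$, which does not imply this inequality. This is why that case is excluded from Theorem \ref{main theorem}.
\end{exmp}

\end{document}
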